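# The first conformal Steklov eigenvalue of every annulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the supremum of the first normalized Steklov eigenvalue in every conformal class on the annulus, and we find all maximizers. For moduli at least that of the critical catenoid, this proves a conjecture of Karpukhin and Métras. For every smaller modulus, rotational symmetry breaks. The maximizer is then unique up to rotation and scaling, and it is an explicit elliptic function.

## 1. Introduction

Let $T=2h>0$ and
$$A=\{z=x+iy:\ |y|\le h\}/2\pi\mathbb Z,\qquad \Gamma_\pm=\{y=\pm h\}.$$
Every compact Riemannian annulus is conformal to exactly one such $A$. A *density* is a smooth positive function $\rho$ on $\partial A$. We write $\rho_\pm=\rho|_{\Gamma_\pm}$ and $m(\rho)=\int_{\partial A}\rho\,dx$. Let $\sigma_1(\rho)$ be the first positive eigenvalue of
$$\Delta\phi=0\ \text{ in }A,\qquad \partial_\nu\phi=\sigma\rho\phi\ \text{ on }\partial A .$$
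This is the Steklov problem of any conformal metric with boundary length element $\rho\,dx$. The first conformal Steklov eigenvalue is
$$\Sigma(T)=\sup_\rho\ \sigma_1(\rho)\,m(\rho).$$
A *maximizer* is a density attaining this supremum, scaled so that $\sigma_1=1$. Let $T_1=2h_1\approx2.40$, where $h_1\tanh h_1=1$. This is the modulus of the critical catenoid.

### Previous results

Karpukhin and Métras [KM] identified conformally extremal Steklov metrics with free boundary $n$-harmonic maps, extending [FS13]. This describes the critical points but does not say which are maximizers. On the annulus, building on [FS11], they constructed a rotationally symmetric critical point for each $T\ge T_1$ and conjectured that it is a maximizer [KM, §2.5]. They proved that maximizers are not rotationally symmetric for $T\le\tilde T\approx1.10$, and they expected this for all $T<T_1$.

The following is also known.

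- Fraser and Schoen [FS16] proved $\Sigma(T)\le\Sigma(T_1)=8\pi/T_1$.
- Matthiesen and Petrides [MP], [P25] proved that $\Sigma(T)>2\pi$ and that $\Sigma(T)$ is attained.
- Medvedev [Me] studied the limits of $\Sigma$ under conformal degeneration.
- Noutchegueme [N] treated higher-dimensional cylinders within the rotationally symmetric class.
- Mukherjee [Mu] solved the analogous Laplace problem on tori, proving a conjecture of Morozov [Mo]. His key step is that the translation orbit of a maximizer has dimension at most one. On the annulus the corresponding statement is vacuous.

To my knowledge, $\Sigma(T)$ was known only for $T=T_1$, and no candidate maximizer was known for $T<T_1$.

### The result

For $H>h$ put
$$s_n=\frac{\sinh nh}{\sinh nH},\qquad p_H(x)=2\sum_{n\ge1}s_n\cos nx,\qquad B=\coth h-2\sum_{n\ge1}(\coth nH-1)\sinh 2nh .$$
Let $b_o(H)$ be the smaller root $b$ of
$$(B-b)\Big(\frac1h-b\Big)=2\sum_{n\ge1}s_n^2. \tag{1}$$
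Let $t\in(0,H)$ be the solution of
$$\coth t=\sum_{n\ge1}\cosh^2(nh)\,\big[\coth(nH-t)-\coth(nH+t)\big].$$
It exists and is unique, because the left side decreases from $\infty$ and the right side increases to $\infty$. Put
$$b_e(H)=\frac12\sum_{n\ge1}\sinh (2nh)\,\big[\coth(nH-t)+\coth(nH+t)-2\coth nH\big].$$

**Theorem.**

**(a)** *If $T\ge T_1$, then*
$$\Sigma(T)=\frac{2\pi T}{T\coth T-1}.$$
*The maximizers are exactly the densities that are constant on each boundary circle and satisfy*
$$\rho_++\rho_-=T\rho_+\rho_-=\frac{T}{T\coth T-1}. \tag{2}$$

**(b)** *If $T<T_1$, then $b_o(H)=b_e(H)$ has exactly one solution $H>h$, and*
$$\Sigma(T)=4\pi\, b_o(H).$$
*The maximizers are exactly the rotations of the density $\rho_+=\rho_-=b_o(H)+p_H$. In particular, none is rotationally symmetric.*

The densities (2) are the rotationally symmetric ones for which the first positive eigenvalues in the Fourier modes $0$ and $1$ both equal $1$. These are the critical points constructed in [KM], so (a) proves their conjecture and adds uniqueness. Part (b) proves the expected symmetry breaking and solves the problem in all remaining conformal classes.

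### Method

We first show that every maximizer has a reflection symmetry. If it is not rotationally symmetric, its harmonic map has positive Hopf differential and satisfies a Lax equation. The Lax equation leaves two possible relations between the boundary circles. A maximum principle excludes one, and the other can be integrated.

The use of balanced Jacobi fields and the test field in Section 4 are adapted from [FS16]. Section 5 is modelled on the use of Shiffman's Jacobi field in [Sh], [MPR], and its Lax equation is a complex form of the one for the Lagrange top. The P-function in Section 6 goes back to Weinberger [W]; see [EM] for its use on spherical domains.

## 2. Preliminaries

Besides classical facts, we use three published results.

- **(A)** If $\Sigma(T)>2\pi$, then a smooth positive maximizer exists [P19].
- **(B)** A maximizer has finitely many first eigenfunctions whose squares sum to $1$ on $\partial A$ [FS13, Proposition 2.8].
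- **(C)** The multiplicity of $\sigma_1$ on an annulus is at most $3$ [FS16], [KKP].

Put
$$Q(\phi)=Q_\rho(\phi)=\int_A|d\phi|^2-\int_{\partial A}\rho\phi^2 .$$
For vector-valued $\phi$ we sum over the components. Call $\phi$ *balanced* if $\int_{\partial A}\rho\phi=0$.

Call $\rho$ *admissible* if $\sigma_1(\rho)\ge1$. Equivalently, $Q\ge0$ on balanced functions. Equivalently again, $Q$ is not negative definite on any two-dimensional space. Thus $\Sigma(T)$ is the supremum of $m(\rho)$ over admissible densities.

For a maximizer, let $E$ be the first eigenspace. We use two standard facts.

- **(F1)** A balanced $\phi$ with $Q(\phi)=0$ has all its components in $E$.
- **(F2)** A harmonic function with zero Cauchy data on a boundary arc vanishes identically. Hence two densities with a common nonzero eigenfunction of eigenvalue $1$ are equal.

**Lemma 1.** *If $T\ge T_1$, the admissible rotationally symmetric densities of largest mass are exactly those satisfying (2). Their mass exceeds $2\pi$ and is at least $4\pi/h$.*

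*If $T<T_1$, every admissible rotationally symmetric density has mass at most $4\pi\tanh h$, and $\Sigma(T)>4\pi\tanh h$.*

*Proof.* Put $\tau=\tanh h$. For constant $\rho_\pm$ put $S=\rho_++\rho_-$ and $P=\rho_+\rho_-$. In the Fourier modes $0$ and $n\ge1$, the Dirichlet-to-Neumann matrices are
$$\mathcal D_0=\frac1T\begin{pmatrix}1&-1\\-1&1\end{pmatrix},\qquad \mathcal D_n=\frac n{\sinh nT}\begin{pmatrix}\cosh nT&-1\\-1&\cosh nT\end{pmatrix}\ge\mathcal D_1 .$$
So $\rho$ is admissible if and only if $\det(\mathcal D_0-\operatorname{diag}\rho_\pm)\le0$ and $\mathcal D_1-\operatorname{diag}\rho_\pm\ge0$. These conditions read
$$P\le S/T,\qquad S\coth T\le 1+P,\qquad S\le2\coth T .$$
They give $S\le S_T:=(\coth T-1/T)^{-1}$, and equality forces (2).

Equations (2) have a positive solution if and only if $S_T\ge 4/T=2/h$. Since $2\coth T=\tau+1/\tau$, this is equivalent to $(h-\tau)(h\tau-1)\ge0$, that is, to $T\ge T_1$. In that case $T>2$, so $1<S_T<2$ and all three conditions hold. This proves the first part.

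Now let $T<T_1$. Testing $\mathcal D_1-\operatorname{diag}\rho_\pm$ on $(1,1)$ gives $S\le2\tau$.

Next take
$$\rho_\pm=\tau\,\frac{1-\alpha^2}{|e^{ix}-\alpha|^2},$$
with $\alpha>0$ so small that $\rho<1/h$. This density has mass $4\pi\tau$. We claim that $\sigma_1(\rho)>1$, which finishes the proof.

Nonzero harmonic functions that are odd in $y$ satisfy $\int_A|d\phi|^2\ge h^{-1}\int_{\partial A}\phi^2$, so $Q(\phi)>0$. Let $\phi\neq0$ be harmonic, balanced and even in $y$, and let $\tilde\phi$ be the harmonic extension of $\phi|_{\Gamma_+}$ to the unit disc $\mathbb D$. Then
$$\int_A|d\phi|^2\ge2\tau\int_{\mathbb D}|d\tilde\phi|^2\ge\int_{\partial A}\rho\phi^2 .$$
The first inequality uses $\tanh nh\ge\tau$, and it is strict if $\phi$ has a Fourier mode of order at least $2$. The second is the Möbius transform of the sharp Steklov inequality on $\mathbb D$. It is strict unless $\phi|_{\Gamma_+}=\operatorname{Re}\big(C\frac{e^{ix}-\alpha}{1-\alpha e^{ix}}\big)$ with $C\in\mathbb C$, and such a function has a mode of order $2$. Hence $Q(\phi)>0$. ∎

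Lemma 1 gives $\Sigma(T)>2\pi$ when $\tanh h\ge\frac12$. For the remaining $T$ this inequality is in [P25], and the Appendix gives a short independent proof. By (A), **a maximizer exists for every $T$**.

## 3. A reflection symmetry

Unless stated otherwise, "even" and "odd" refer to $x\mapsto-x$.

**Lemma 2.** *After a rotation, every maximizer is even.*

*Proof.* Let $\lambda(\theta)$ be the infimum of $\int_A|d\phi|^2/\int_{\partial A}\rho\phi^2$ over $\phi\in H^1(A)$ vanishing outside $\{\theta<x<\theta+\pi\}$. It is continuous and $2\pi$-periodic. By the intermediate value theorem we may rotate so that $\lambda(0)=\lambda(\pi)$. This common value is at least $1$, since otherwise $Q_\rho$ would be negative on two functions supported in opposite halves of $A$. Odd functions vanish on $x=0$ and $x=\pi$, so $Q_\rho\ge0$ on them.

Let $\bar\rho$ be the even part of $\rho$. Then $Q_{\bar\rho}=Q_\rho$ on even functions and on odd functions, and these two spaces are $Q_{\bar\rho}$-orthogonal. Hence $\bar\rho$ is admissible. It has the same mass as $\rho$, so it is a maximizer.

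By (B), not all first eigenfunctions of $\bar\rho$ are odd, so there is a nonzero even one, $\phi$. It is also balanced for $\rho$, and $Q_\rho(\phi)=0$. By (F1) and (F2), $\rho=\bar\rho$. ∎

**From here through Section 6, $\rho$ is an even maximizer that is not rotationally symmetric.** Put $A^+=[0,\pi]\times[-h,h]$ and $m_\pm=\int_{\Gamma_\pm}\rho$. A prime denotes $\partial_x$.

**Lemma 3.**

1. *$m_\pm<2\pi$.*
2. *A nonzero odd element of $E$ has no zero with $0<x<\pi$. Hence the odd part of $E$ has dimension at most one.*
3. *An even element of $E$ cannot have signs $+,-,+,-$ at four cyclically ordered points of $\partial A^+$.*
4. *There is a map $u=(u_1,u_2,w)$ with components in $E$ and $|u|=1$ on $\partial A$, such that $u_1,u_2$ are even, $w$ is odd and positive for $0<x<\pi$, and*
$$\int_{\partial A}\rho\,w'\ne0. \tag{3}$$

*Proof.* (1) Embed $A$ conformally in $\overline{\mathbb D}$ by a map $\varphi$ sending $\Gamma_+$ to the unit circle. By the Szegő–Hersch centering lemma we may assume $\int_{\Gamma_+}\rho\varphi=0$. The form $Q_+(\phi)=\int_A|d\phi|^2-\int_{\Gamma_+}\rho\phi^2$ dominates $Q$, so it is not negative definite on any plane. It is negative on constants, and the components of $\varphi$ are $Q_+$-orthogonal to constants. Thus $Q_+(\varphi)\ge0$, that is, $m_+\le2\operatorname{Area}\varphi(A)<2\pi$. The same argument applies to $m_-$.

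(2) Let $0\neq\phi\in E$ be odd. The odd extension of $|\phi|$ from $A^+$ lies in $E$ by (F1). It is positive for $0<x<\pi$ by the strong maximum principle and Hopf's lemma.

(3) Otherwise, by the Jordan curve theorem, the function has at least three nodal domains in the rectangle $A^+$. Restrict it to two of them and extend these restrictions evenly. Some nontrivial combination of the two is balanced and has $Q=0$. It lies in $E$ and vanishes on an open set, which is impossible.

(4) Replace each function in (B) by its even and odd parts. The squares still sum to $1$ on $\partial A$. By part 2, the odd parts can be combined into a single function $w$, nonnegative on $A^+$.

The resulting map $u$ satisfies $\partial_\nu u'=\rho u'+\rho'u$ and $u\cdot u'=0$ on $\partial A$, so $Q(u')=0$. If $u'$ were balanced, (F1) would give $\rho'\equiv0$. So $u'$ is not balanced. The derivatives of the even components are odd, hence balanced, and (3) follows.

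In particular $w\ne0$. By (C), the even part of $E$ has dimension at most two. An orthogonal transformation therefore reduces the even components to two, which need not be independent. ∎

Put $r=\pm\rho$ on $\Gamma_\pm$, so that $u_y=ru$ on $\partial A$. The map
$$\gamma=u_x-iu_y:A\to\mathbb C^3$$
is holomorphic and smooth up to the boundary. Dot and cross products are extended complex-bilinearly. The Hopf differential $\gamma\cdot\gamma$ is real on $\partial A$, so it is a real constant $c$. On $\partial A$ we obtain
$$|u'|^2=r^2+c,\qquad u\cdot u''=-(r^2+c),\qquad u'\cdot u''=rr',\qquad u\cdot u'''=-3rr'. \tag{4}$$

## 4. The Hopf differential is positive

**Lemma 4.** $c>0$.

*Proof.* Let $\eta$ be the harmonic function equal to $-w/r$ on $\partial A$. It is odd, so there is a single-valued even function $\xi$ with $\xi+i\eta$ holomorphic. With $\mathbf e=(0,0,1)$, define the harmonic map
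$$V=\mathbf e+\operatorname{Re}\big((\xi+i\eta)\gamma\big)=\mathbf e+\xi u_x+\eta u_y .$$
Its first two components are odd. By (3), adding a constant to $\xi$ makes the third balanced. Hence $Q(V)\ge0$.

On $\partial A$ we have $V=\mathbf e-wu+\xi u'$, and the Cauchy–Riemann equations give $V_y=-(\eta u'-\xi ru)'$. By (4),
$$V'\cdot u'=(\xi'-w)(r^2+c)+\xi rr',\qquad V'\cdot u=-w'-\xi(r^2+c),$$
$$|V|^2=1-w^2+2\xi w'+\xi^2(r^2+c).$$
Using $\eta r=-w$ and $\xi'=\eta_y$, we get
$$V'\cdot(\eta u'-\xi ru)-r|V|^2=c\,\eta\eta_y+\frac{c\,w^2}{r}+r(2w^2-1)-(\xi rw)' .$$
Integrate over $\Gamma_+$ and subtract the integral over $\Gamma_-$. This gives
$$Q(V)=c\int_A|d\eta|^2+c\int_{\partial A}\frac{w^2}\rho+\int_{\partial A}\rho\,(2w^2-1). \tag{5}$$

Suppose $c\le0$, and give $\Gamma_\pm$ the length element $\rho\,dx$. By (4), the map $u:\Gamma_\pm\to S^2$ is then $1$-Lipschitz. The function $w$ vanishes at $x=0$ and $x=\pi$, and these points bisect the length of $\Gamma_\pm$. Thus $|w|\le\sin s$, where $s\le m_\pm/4<\pi/2$ is the distance to the nearer of the two points. Therefore
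$$\int_{\Gamma_\pm}\rho\,(2w^2-1)\le-4\int_0^{m_\pm/4}\cos2s\,ds=-2\sin\frac{m_\pm}2<0 .$$
Now (5) gives $Q(V)<0$, a contradiction. ∎

## 5. A Lax equation

On $\partial A$ put $\mathbf n=u\times u'$. Since $c>0$, the vectors $u,u',\mathbf n$ form an orthogonal frame.

**Lemma 5.** *There are $\mathbf k\in\mathbb R^3$ with $\mathbf k\perp\mathbf e$, real constants $\beta,a_\pm,\delta_\pm$, and a holomorphic map $M:A\to\mathbb C^3$ such that*
$$\gamma'=M\times\gamma,\qquad M'=-i\,\mathbf k\times\gamma . \tag{6}$$
*Moreover, with $f=\mathbf k\cdot u\in E$, we have on $\Gamma_\pm$*
$$r=f+a_\pm,\qquad \mathbf k\cdot\mathbf n=\beta+\delta_\pm r,\qquad M=\mathbf n-\delta_\pm u-i\,\mathbf k\times u. \tag{7}$$

*Proof.* Consider the harmonic map $J=\operatorname{Im}(\gamma\times\gamma')$. On $\partial A$ we have $\gamma=u'-iru$, so
$$\gamma\times\gamma'=(u'\times u''-r^2\mathbf n)+i(r'\mathbf n-r\mathbf n'). \tag{8}$$
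In particular $J\cdot u=0$ there. Since $J_y=\partial_x\operatorname{Re}(\gamma\times\gamma')$,
$$J_y-rJ=u'\times(u'''+3rr'u)=D'u,\qquad D:=\det(u,u',u'').$$
The last equality holds because both factors of the cross product are orthogonal to $u$, by (4).

The first two components of $J$, like those of $u'$, are odd. By (3) we can choose $\beta$ so that $W=J-\beta u'$ is balanced. On $\partial A$,
$$W\cdot u=0,\qquad W_y-rW=(D-\beta r)'\,u .$$
Hence $Q(W)=0$, and by (F1) the components of $W$ lie in $E$. It follows that $(D-\beta r)'=0$. We write $D=\beta r-c\delta_\pm$ on $\Gamma_\pm$.

By Lemma 3(2), $W_j=\alpha_jw$ for $j=1,2$ and some constants $\alpha_j$. Then $W\cdot u=0$ on $\partial A$ gives $W_3=-\alpha_1u_1-\alpha_2u_2$. So for some $\mathbf k\perp\mathbf e$,
$$J=\beta u'-c\,\mathbf k\times u\quad\text{on }A. \tag{9}$$

On $\partial A$ we have $u''=-(r^2+c)u+(rr'u'+D\mathbf n)/(r^2+c)$. Substituting this in (8) gives
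$$\operatorname{Re}(\gamma\times\gamma')=c\,\mathbf n+Du,\qquad J=\frac{c\,r'\mathbf n+rD\,u'}{r^2+c}. \tag{10}$$
The scalar products of (9) with $\mathbf n$ and with $u'$ now read
$$cr'=cf',\qquad rD=\beta(r^2+c)-c\,\mathbf k\cdot\mathbf n .$$
These are the first two identities in (7).

Define $M=(\gamma\times\gamma'-i\beta\gamma)/c$. Since $\gamma\cdot\gamma=c$ and $\gamma\cdot\gamma'=0$, we have $M\times\gamma=\gamma'$. By (9), $\operatorname{Im}M=-\mathbf k\times u$, which gives $M'=-i\,\mathbf k\times\gamma$. By (10), $\operatorname{Re}M=\mathbf n-\delta_\pm u$ on $\Gamma_\pm$. ∎

For $\varepsilon\in\{1,-1\}$ put $L=\mathbf k+\varepsilon M-i\gamma$. Then (6) gives the Lax equation
$$L'=i\varepsilon\,\gamma\times L. \tag{11}$$
By (7), on $\Gamma_\pm$,
$$L=-(a_\pm+\varepsilon\delta_\pm)\,u+v+i\varepsilon\,u\times v,\qquad v:=\mathbf k-fu+\varepsilon\mathbf n\perp u. \tag{12}$$
By (11), $L\cdot L$ is constant. Evaluating it on both circles gives
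$$(a_++\varepsilon\delta_+)^2=(a_-+\varepsilon\delta_-)^2. \tag{13}$$
On $\partial A$ we also have $\mathbf k\cdot\operatorname{Im}L=-f'=-r'\not\equiv0$. Since (11) is linear, $L$ vanishes nowhere.

## 6. The two circles carry the same density

**Lemma 6.** $a_-=-a_+$ *and* $\delta_-=-\delta_+$.

*Proof.* By (13), it suffices to show that $a_++\varepsilon\delta_+\ne a_-+\varepsilon\delta_-$ for both values of $\varepsilon$. Suppose that for some $\varepsilon$ both sides equal $-\kappa$.

*Step 1: $u|_{\partial A}$ extends to a weakly conformal map $N:A\to S^2$.*

Write $L=X+iY$ with $X,Y$ real. Then $X\cdot Y=0$ and $|X|^2-|Y|^2=\kappa^2$. Since $L\neq0$, we have $X\ne0$. The smooth unit vector field
$$N=\frac{\kappa X+\varepsilon X\times Y}{|X|^2}$$
is the unique solution of
$$N\cdot X=\kappa,\qquad N\times X=\varepsilon Y. \tag{14}$$
By (12), $N=u$ on both boundary circles.

Write $\mathbf q^\top=\mathbf q-(\mathbf q\cdot N)N$. If a directional derivative of $L$ has the form $\dot L=\varepsilon(\mathbf p+i\mathbf q)\times L$ with $\mathbf p,\mathbf q$ real, then
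$$\dot N=\varepsilon\,\mathbf p\times N+\mathbf q^\top .$$
Indeed, the $\mathbf p$ term is a rigid rotation. For $\mathbf p=0$ we have $\dot X=(\mathbf q\cdot N)X-(\mathbf q\cdot X)N$ and $\varepsilon\dot Y=\mathbf q\times X$, and $\dot N=\mathbf q^\top$ solves the differentiated equations (14). Thus (11) gives
$$N_x=u_x^\top+\varepsilon\,u_y\times N,\qquad N_y=u_y^\top-\varepsilon\,u_x\times N. \tag{15}$$

It follows that $N_y=\varepsilon N\times N_x$, so $N$ is holomorphic or antiholomorphic. With $\Lambda=|N_x|^2$ and $\Delta=\partial_x^2+\partial_y^2$ we get
$$\Delta N=-2\Lambda N,\qquad \langle du,dN\rangle=N_x\cdot(u_x+\varepsilon u_y\times N)=\Lambda .$$
On $\partial A$ we have $\Lambda=\rho^2+c>0$. Green's formula gives
$$\int_A\Lambda=\int_{\partial A}N\cdot\partial_\nu u=m(\rho). \tag{16}$$

Put $\zeta=1-N\cdot u$. It is positive in the interior, because $|u|<1$ there. It satisfies
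$$\Delta\zeta+2\Lambda\zeta=0\ \text{ in }A,\qquad \zeta=0,\quad\partial_\nu\zeta=-\rho\ \text{ on }\partial A. \tag{17}$$

*Step 2: $N$ has no branch points.*

By (17), the lowest Dirichlet eigenvalue of $-\Delta-2\Lambda$ is $0$, and its eigenspace is spanned by $\zeta$. This has the following consequence.

> $(*)$ If $\phi=\mathbf b\cdot N$, with $\mathbf b\in\mathbb R^3$, has an interior zero, then every component $\Omega$ of $\{\phi\ne0\}$ meets $\partial A$.

Otherwise $\phi1_\Omega\in H^1_0(A)$ would be a lowest eigenfunction with an interior zero.

The components $N_1,N_2$ are even and $N_3$ is odd. This holds on $\partial A$, and it propagates by uniqueness for the second equation in (15), viewed as an ODE in $y$.

Thus $N_3\ge0$ on $\partial A^+$, and $(*)$ gives $N_3\ge0$ on $A^+$. So $N_3$ is superharmonic on $A^+$ and positive in its interior. By Hopf's lemma, $dN\ne0$ on the open vertical sides of $A^+$. By symmetry, it remains to exclude a branch point $z_0$ in the interior of $A^+$.

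Choose a unit vector $\mathbf b$ orthogonal to $\mathbf e$ and to $N(z_0)$. The function $\phi=\mathbf b\cdot N$ is even. Its zero set is the preimage of a great circle through the branch value $N(z_0)$, so it divides a neighbourhood of $z_0$ into at least four sectors of alternating sign. Let $\Omega_1,\dots,\Omega_4$ be the components of $\{\phi\ne0\}\cap A^+$ containing four consecutive sectors. By $(*)$ and evenness, each of them meets $\partial A$.

These components are distinct. If $\Omega_1=\Omega_3$, then a Jordan curve in $\Omega_1\cup\{z_0\}$, lying in the interior of $A^+$, would enclose $\Omega_2$ or $\Omega_4$ and separate it from $\partial A$. Similarly $\Omega_2\ne\Omega_4$.

We can therefore join $z_0$ to $\partial A\cap A^+$ by four arcs, one in each $\Omega_j$, that are disjoint apart from $z_0$. Their endpoints lie on $\partial A^+$ in the same cyclic order as the sectors. At these endpoints $\mathbf b\cdot u=\phi$ alternates in sign, contradicting Lemma 3(3).

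*Step 3: the contradiction.*

By Step 2, $\Lambda|dz|^2$ is a smooth metric of curvature $1$ on $A$. Let $\nabla$ and $\tilde\Delta$ refer to this metric, so that $\tilde\Delta\zeta=-2\zeta$. Bochner's formula gives
$$\tfrac12\tilde\Delta\big(|\nabla\zeta|^2+\zeta^2\big)=|\nabla^2\zeta|^2-2\zeta^2\ge0 .$$
On $\partial A$ we have $|\nabla\zeta|^2+\zeta^2=\rho^2/(\rho^2+c)<1$, by Lemma 4. Hence $|\nabla\zeta|^2<1-\zeta^2$ on $A$, and
$$\tilde\Delta\log(1+\zeta)=-\frac{2\zeta}{1+\zeta}-\frac{|\nabla\zeta|^2}{(1+\zeta)^2}>-1 .$$
Integrating and using (17) gives $-m(\rho)>-\int_A\Lambda$. This contradicts (16). ∎

**Lemma 7.** *We have $\rho_+=\rho_-$, and this function has minimal period $2\pi$. The function $f$ is odd in $y$.*

*Proof.* Expand $\mathbf k$ in the frame $u,u',\mathbf n$:
$$|\mathbf k|^2=f^2+\frac{f'^2+(\mathbf k\cdot\mathbf n)^2}{r^2+c}.$$
By (7) and Lemma 6, both $\rho_+$ and $\rho_-$ solve
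$$\rho'^2=\Pi(\rho),\qquad \Pi(s):=(s^2+c)\big(|\mathbf k|^2-(s-a_+)^2\big)-(\beta+\delta_+s)^2 .$$

If $\rho'$ vanished on an arc, then $f'$ would have zero Cauchy data there. By (F2) and (7), $\rho$ would then be rotationally symmetric. So $\{\rho'\neq0\}$ is dense in $\partial A$, and $\rho''=\frac12\frac{d\Pi}{ds}(\rho)$ everywhere. Thus each $\rho_\pm$ oscillates between two consecutive simple roots of $\Pi$. Let $I_\pm$ be its range.

*The period.* Suppose that $\rho_+$ or $\rho_-$ has period $2\pi/j$ with $j\ge2$. By (7) and (F2), so do $f$ and the whole density $\rho$. Then $\tilde w=\sum_{l=1}^jw(x+2\pi l/j,y)$ is an odd element of $E$ that vanishes at $x=\pi/j$. By Lemma 3(2) it is zero. This gives $j\int\rho w'=\int\rho\tilde w'=0$, contradicting (3).

So both $\rho_\pm$ have minimal period $2\pi$. They are monotone on $[0,\pi]$, and
$$m_\pm=2\int_{I_\pm}\frac{s\,ds}{\sqrt{\Pi(s)}} .$$

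*The range.* Suppose $I_+\ne I_-$. Then the two intervals are disjoint, and their endpoints are the four roots of the monic quartic $-\Pi$. The function $s/\sqrt{-\Pi(s)}$ has a holomorphic branch on $\mathbb C\setminus(I_+\cup I_-)$ that behaves like $1/s$ at infinity. The square root equals $i\sqrt\Pi$ on the upper side of the right interval and $-i\sqrt\Pi$ on the upper side of the left one. Shrinking a large circle onto the two intervals gives $|m_+-m_-|=2\pi$. This contradicts Lemma 3(1).

Hence $I_+=I_-$, and $\rho_-(x)$ equals either $\rho_+(x)$ or $\rho_+(x+\pi)$.

*The phase.* In the second case, $\rho$ is invariant under $(x,y)\mapsto(\pi-x,-y)$. By Lemma 3(2), so is $w$. Then $w'$ changes sign under this map, which again contradicts (3).

Thus $\rho_+=\rho_-$. By (7) and Lemma 6, $f(x,-h)=-f(x,h)$, so $f$ is odd in $y$. ∎

**Proposition 8.** *After a rotation by $0$ or $\pi$, there are $H>h$ and constants $b,g_0$ such that*
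$$\rho_\pm=b+p_H,\qquad f=g_0y+2\sum_{n\ge1}\frac{\sinh ny}{\sinh nH}\cos nx. \tag{18}$$

*Proof.* Consider the holomorphic function $g=i\,\mathbf k\cdot\gamma=f_y+if_x$. By (6), the functions $M\cdot\gamma$, $M\cdot\mathbf k$ and $M\cdot M-2g$ are constant, and
$$\gamma''=-g\gamma+ic\,\mathbf k+(M\cdot\gamma)M-(M\cdot M)\gamma .$$
Taking the scalar product with $i\mathbf k$ gives
$$g''=-3g^2+C_1g+C_2$$
for some constants $C_1,C_2$.

By Lemma 7, on the line $y=0$ the function $g$ is real and even, with minimal period $2\pi$. In particular $C_1,C_2$ are real. The function $G=C_1/12-g/2$ is then a nonconstant real periodic solution of a Weierstrass equation $G'^2=4G^3-g_2G-g_3$. So the cubic has three distinct real roots. After a shift by $0$ or $\pi$ we have $G(z)=\wp(z+iH)$, where $\wp$ has periods $2\pi$ and $2iH$ for some $H>0$. Since $g$ has no pole on $A$, we have $H>h$.

The classical expansion
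$$\wp(z+iH)=\text{const}-\sum_{n\ge1}\frac{n\cos nz}{\sinh nH},\qquad |y|<H,$$
together with $f=\int_0^y\operatorname{Re}g\,dy$, gives the formula for $f$. The formula for $\rho$ follows from (7). ∎

## 7. The parameters, and proof of the theorem

For any $H>h$, write $p=p_H$ and define the harmonic function
$$\psi=\sum_{n\in\mathbb Z}\frac{\cosh ny}{\sinh(nH-t)}\,e^{inx}.$$
Let $[\,\cdot\,]_j$ denote the coefficient of $e^{ijx}$ on $\Gamma_+$.

**Lemma 9.** *We have*
$$[p^2]_j=s_j\,(j\coth jh-B)\qquad(j\ge1), \tag{19}$$
$$[p\psi]_j=\frac{j\sinh jh-b_e\cosh jh}{\sinh(jH-t)}\qquad(j\in\mathbb Z), \tag{20}$$
$$[\,|\psi|^2]_j=s_j\,(2b_e-B-j\coth jh)\qquad(j\ge1). \tag{21}$$

*Proof.* Put $\chi_n=\coth(nH-t)-\operatorname{sgn}n$. Put $\chi^0_n=\coth nH-\operatorname{sgn}n$ for $n\neq0$, and $\chi_0^0=0$. Both sequences are $O(e^{-2|n|H})$, and $\chi^0$ is odd. With sums over $\mathbb Z$, the definitions of $t$, $B$ and $b_e$ say that
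$$\sum\chi_n\cosh^2nh=0,\qquad \sum\chi_n^0\sinh2nh=\coth h-B,\qquad \sum(\chi_n-\chi^0_n)\sinh2nh=2b_e .$$

Fix $j$, and put $l=j-n$ and $\omega_n=\operatorname{sgn}n+\operatorname{sgn}l$. This finitely supported sequence is symmetric under $n\leftrightarrow l$, and
$$\sum\omega_n=2j,\qquad \sum\omega_n\cosh (l-n)h=2\coth h\sinh jh .$$
Apply the identity $\dfrac1{\sinh\alpha\sinh\beta}=\dfrac{\coth\alpha+\coth\beta}{\sinh(\alpha+\beta)}$ to each convolution. The addition formulas then give
$$\begin{aligned}
\sinh (jH)\,[p^2]_j&=\sum_n\sinh nh\,\sinh lh\,(\omega_n+\chi^0_n+\chi^0_l)\\
&=j\cosh jh-\coth h\sinh jh+\sinh jh\sum\chi_n^0\sinh2nh,\\[4pt]
\sinh(jH-t)\,[p\psi]_j&=\sum_n\cosh nh\,\sinh lh\,(\omega_n+\chi_n+\chi^0_l)\\
&=\sinh jh\Big(j+\sum\chi_n\cosh^2nh\Big)-\tfrac12\cosh jh\sum(\chi_n-\chi_n^0)\sinh2nh,\\[4pt]
-\sinh (jH)\,[\,|\psi|^2]_j&=\sum_n\cosh nh\,\cosh lh\,(\omega_n+\chi_n-\chi_{-l})\\
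&=j\cosh jh+\coth h\sinh jh-\sinh jh\sum\chi_n\sinh2nh .
\end{aligned}$$
Substituting the three defining relations proves the lemma. ∎

We record two consequences.

**(I)** A function $f$ of the form (18) satisfies $\partial_\nu f=(b+p)f$ if and only if $g_0h=B-b$ and $b$ solves (1). This follows by comparing Fourier coefficients and using (19). The roots of (1) lie strictly on either side of the interval between $B$ and $1/h$, so
$$b_o<\min(B,1/h),$$
and the other root exceeds $1/h$. Let $f_H$ denote the solution with $b=b_o$.

**(II)** By (20), $\partial_\nu\psi=(b_e+p)\psi$. Moreover, $\operatorname{Im}\psi$ is odd and positive for $0<x<\pi$. Indeed, expanding $1/\sinh$ in a geometric series gives
$$\operatorname{Im}\psi=2\sum_{d\ge1\text{ odd}}\cosh (dt)\sum_\pm\sum_{n\ge1}e^{-n(dH\pm y)}\sin nx,$$
and $\sum_{n\geq1} q^n\sin nx=q\sin x/(1-2q\cos x+q^2)>0$ for $0<q<1$.

**Lemma 10.** *The equation $b_o(H)=b_e(H)$ has at most one solution $H>h$.*

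*Proof.* All quantities depend smoothly on $H$. Let a dot denote $d/dH$. Differentiating the equations in (I) and (II) and using Green's formula gives
$$\int_{\Gamma_+}(\dot b_o+\dot p)f_H^2=0,\qquad\int_{\Gamma_+}(\dot b_e+\dot p)|\psi|^2=0 .$$
The function $\dot p$ has mean zero, and $[\dot p]_j=\dot s_j<0$ for $j\geq1$. By (19),
$$[f_H^2]_j=s_j\,(j\coth jh+B-2b_o)>0\qquad(j\ge1),$$
since $b_o<B$ and $b_o<1/h<j\coth jh$. Hence $\dot b_o>0$.

Where $b_e=b_o$, equation (21) gives
$$[\,|\psi|^2]_j=-[f_H^2]_j<0\qquad(j\ge1), \tag{22}$$
and therefore $\dot b_e<0$. Thus $b_o-b_e$ has positive derivative at each of its zeros, so it has at most one zero. ∎

**Proof of the Theorem.** A maximizer $\rho$ exists. Suppose that it is not rotationally symmetric. By Lemma 2 and Proposition 8, after a rotation it has the form (18), with $f\in E$.

The function $y$ is balanced, so $0\le Q(y)=4\pi h(1-bh)$. By (I), this forces $b=b_o(H)$, and therefore
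$$\Sigma(T)=4\pi b_o(H)<4\pi/h. \tag{23}$$
Green's formula for $w$ and $\operatorname{Im}\psi$ gives $(b-b_e)\int_{\partial A}w\operatorname{Im}\psi=0$. The integral is nonzero by Lemma 3 and (II). Hence $b_o(H)=b_e(H)$.

If $T\ge T_1$, then (23) contradicts Lemma 1. So every maximizer is rotationally symmetric, and Lemma 1 gives (a).

If $T<T_1$, then Lemma 1 shows that no maximizer is rotationally symmetric. So every maximizer is a rotation of $b_o(H)+p_H$ for some $H$ with $b_o(H)=b_e(H)$. In particular such an $H$ exists, and it is unique by Lemma 10. Rotations of a maximizer are maximizers, so (b) follows. ∎

**Remark.** In case (b), equation (22) shows that $|\psi|^2+f_H^2$ is constant on $\partial A$. A multiple of $(\operatorname{Re}\psi,\operatorname{Im}\psi,f_H)$ is therefore an explicit non-rotational free boundary harmonic map $A\to\mathbb B^3$ of spectral index one. These maps extend the family of [KM] to every modulus $T<T_1$.

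## Appendix. The inequality $\Sigma(T)>2\pi$ for $\tanh h\le\frac12$

This inequality is due to Matthiesen and Petrides [MP], [P25]. We include a direct proof so that the theorem depends only on (A), (B) and (C).

Put $k=\pi/(2h)$ and $q=e^{-k\pi}$. Then $k>2.85$ and $\sqrt q<1/80$. Let $s=\operatorname{sech}kx$ and $\tilde s=\sum_{j\in\mathbb Z}s(x+2\pi j)$. For $|x|\le\pi$ we have $s\le\tilde s\le s+3q$. On both circles define
$$\rho=(1-9q)\,ks\ \text{ for }|x|\le\tfrac\pi2,\qquad \rho=\tfrac43\,ks\ \text{ for }\tfrac\pi2<|x|\le\pi .$$
The mass on each circle is at least $\pi+\frac43\arctan\sqrt q-34q>\pi$.

We show that $Q_\rho\ge0$ on a subspace of codimension one. Any smooth positive density below $\rho$ is then admissible, and one can be chosen with mass above $2\pi$.

By symmetry we may treat the parity classes separately. We use the standard supersolution criterion: if $\phi_0>0$ is harmonic on a subdomain and $\partial_\nu\phi_0\ge\rho\phi_0$ along $\partial A$, then $Q_\rho\ge0$ on functions supported in that subdomain. The map $\Phi=\tanh(kz/2)$ sends the strip $|y|<h$ onto $\mathbb D$. On $y=\pm h$ it satisfies $\Phi=\tanh kx\pm is$ and $\partial_\nu\Phi=ks\,\Phi$.

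*Functions odd in $x$.* On $0<x<\pi$ take
$$\phi_0=\operatorname{Re}\Phi-\frac x{2\pi}\ge\tanh\frac{kx}2-\frac x{2\pi}>0 .$$
Along $\partial A$ we have $\partial_\nu\phi_0/\phi_0\ge ks/(1-\frac x{2\pi})\ge\rho$.

*Functions odd in $y$.* On $y>0$ take $\phi_0=\sum_j\operatorname{Im}\Phi(z+2\pi j)+3qy/h$. On $\Gamma_+$ we have $\phi_0\le s+6q$ and $\partial_\nu\phi_0\ge k(s^2+6q/\pi)$. For $|x|\le\pi/2$,
$$\rho\phi_0/k\le s^2+q(6s-9s^2)\le s^2+q .$$
For $\pi/2<|x|\le\pi$ we have $s\le2\sqrt q$, so
$$\rho\phi_0/k\le s^2+q\big(\tfrac43+16\sqrt q\big)<s^2+6q/\pi .$$

*Functions even in both variables.* These descend to the quotient of $A$ by $z\mapsto-z$. The quotient is conformally a disc, and its harmonic measure at $0$ is $k\tilde s\,dx/\pi$. The sharp Steklov inequality on the disc gives
$$\int_A|d\phi|^2\ge2\int_{\partial A}k\tilde s\,\phi^2\ge\int_{\partial A}\rho\phi^2\qquad\text{whenever}\quad\int_{\partial A}\tilde s\,\phi=0 . \qquad ∎$$
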